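\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ep}{\epsilon}\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}\DeclareMathOperator{\pc}{pc}

\begin{document}

\title{Quasi-isometries and abstract commensurators\\ of generic Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
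We prove that almost all Artin groups are quasi-isometrically rigid. Label the pairs from a set of $N$ generators independently, according to any fixed distribution which gives positive weight to $2$, to $\infty$ and to some odd number. With probability tending to $1$, the resulting Artin group $G$ has the following properties. Its quasi-isometry group, its abstract commensurator and its automorphism group are all equal to $G\rtimes\Z/2\Z$. Every finitely generated group quasi-isometric to $G$ is virtually isomorphic to $G$. The defining graph is a complete quasi-isometry invariant of $G$ among Artin groups with at least one infinite label. The dimension of these groups tends to infinity with $N$, and every Artin group is a parabolic subgroup of a group which is rigid in this sense.

The probabilistic statement is deduced from an explicit criterion on the defining graph. The first step of the proof applies to all Artin groups: it exhibits a family of parabolic subgroups which every quasi-isometry must respect.
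\end{abstract}

\section*{Introduction and statement of results}

Fix a finite simplicial graph $\Delta$ with nonempty vertex set $S$, in which each edge $\{s,t\}$ has an integer label $m_{st}\geq2$. For distinct non-adjacent vertices put $m_{st}=\infty$. The \emph{Artin group} with \emph{defining graph} $\Delta$ is
\[
G=G(\Delta)=\bigl\langle\, S \bigm| \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\,\bigr\rangle ,
\]
and its quotient by the squares of the generators is the Coxeter group $W$. A subset $T\subset S$ generates subgroups $G_T$ and $W_T$. Conjugates of the groups $G_T$ are called \emph{parabolic subgroups}, and conjugates of elements of $S$ are called \emph{reflections}. The set $T$ is \emph{spherical} if $W_T$ is finite, and the \emph{dimension} of $G$ is the largest cardinality of a spherical set.

Every Artin group admits the group $\Aut(\Delta)$ of label preserving graph automorphisms, and the \emph{global inversion} $\ep$ which inverts each generator. Put
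\[
\widehat G=G\rtimes\bigl(\gen{\ep}\times\Aut(\Delta)\bigr).
\]
Crisp \cite{Cr} proved that $\widehat G$ is the whole abstract commensurator of $G$ for a class of triangle-free graphs of large type (no label equal to $2$). Huang and Osajda \cite{HO} extended this from commensurations to quasi-isometries. Huang, Osajda and Vaskou \cite{HOV} treated many graphs of large type with triangles; see also \cite{Va,BMV}. All these groups have dimension $2$. Our purpose is to show that the same rigidity holds in arbitrarily high dimension, and is in fact the typical behaviour of an Artin group.

\begin{defn}[Clusters]
Let $G$ have dimension $n$. A \emph{top simplex} is a spherical set of cardinality $n$, and two top simplices are \emph{adjacent} if they share $n-1$ elements. A \emph{cluster} is a class of the equivalence relation generated by adjacency. The \emph{support} of a cluster is the union of its members.
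\end{defn}

\begin{defn}[EOC defining graph]
We call $\Delta$ an \emph{EOC graph} if it satisfies the following three conditions.
\begin{description}
\item[\rm(E)] Given disjoint sets $A,B\subset S$ with $|A|+|B|\leq7$, there is a vertex $v\notin A\cup B$ with $m_{va}=2$ for all $a\in A$ and $m_{vb}=\infty$ for all $b\in B$.
\item[\rm(O)] Any two vertices are joined by a path of edges with odd labels.
\item[\rm(C)] No cluster has support equal to $S$.
\end{description}
\end{defn}

Condition (O) says that all reflections are conjugate. Note that no restriction is placed on the types of spherical or affine subgraphs which may occur in $\Delta$.

\begin{thm}\label{T1}
Let $\Delta$ be an EOC graph and let $\Delta'$ be any defining graph which is not complete. Every quasi-isometry $q\colon G(\Delta)\to G(\Delta')$ lies at bounded distance from a unique map of the form
\[
x\longmapsto g\cdot\sigma\ep^{i}(x),
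\]
where $g\in G(\Delta')$, $i\in\{0,1\}$, and $\sigma$ is induced by a label preserving isomorphism $\Delta\to\Delta'$. The bound depends only on the two graphs and the quasi-isometry constants.
\end{thm}

In particular, $G(\Delta')$ is quasi-isometric, abstractly commensurable or isomorphic to $G(\Delta)$ only if the two labelled graphs are isomorphic.

\begin{thm}\label{T2}
Let $G=G(\Delta)$, where $\Delta$ is an EOC graph.
\begin{itemize}
\item[\rm(i)] The natural maps $\widehat G\to\Aut(G)\to\Comm(G)\to\QI(G)$ are isomorphisms.
\item[\rm(ii)] Every finitely generated group quasi-isometric to $G$ admits a homomorphism to $\widehat G$ with finite kernel and finite index image.
\end{itemize}
\end{thm}

Here $\Comm(G)$ is the abstract commensurator, and $\QI(G)$ is the group of self quasi-isometries modulo bounded distance.

To our knowledge, rigidity of this kind was previously known above dimension $2$ only for a few families of spherical and affine type (modulo the centre), which are virtually mapping class groups of punctured spheres \cite{CC,BKMM}. For right-angled Artin groups with finite outer automorphism group, Huang \cite{Hu} proved that the defining graph is a quasi-isometry invariant, extending work of Bestvina, Kleiner and Sageev \cite{BKS}. The quasi-isometry groups are then much larger than $\widehat G$.

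\subsection*{Random Artin groups}

Let $\mu$ be a probability measure on $\{2,3,\dots\}\cup\{\infty\}$. Define a random graph $\Delta_N$ on $N$ vertices by choosing the values $m_{st}$ independently with law $\mu$.

\begin{thm}\label{T3}
Suppose that $\mu$ gives positive weight to $2$, to $\infty$ and to some odd number. With probability tending to $1$ as $N\to\infty$, the graph $\Delta_N$ is an EOC graph with no nontrivial automorphism. Thus Theorems \ref{T1} and \ref{T2} apply to $G=G(\Delta_N)$, and $\QI(G)=G\rtimes\gen{\ep}$. The dimension of $G$ is $(2+o(1))\log N/\log(1/\mu(2))$.
\end{thm}

\begin{example}[Bounded labels]
Fix $M\geq3$ and take $\mu$ uniform on $\{2,\dots,M,\infty\}$. Then, among the defining graphs on $N$ given vertices with labels at most $M$, the proportion which define a quasi-isometrically rigid group tends to $1$. This is the model of Goldsborough and Vaskou \cite{GV}. They let $M$ grow with $N$, and show that for rapid growth the group falls into previously understood classes of dimension $2$. For the right-angled model see \cite{CF}.
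\end{example}

\begin{example}[Prescribed parabolic subgroups]
A fixed labelled graph whose labels (including $\infty$) have positive weight is a full subgraph of $\Delta_N$ with probability tending to $1$. Hence every Artin group is a parabolic subgroup of an Artin group to which Theorems \ref{T1} and \ref{T2} apply.
\end{example}

\subsection*{Quasi-isometries of arbitrary Artin groups}

The first half of the proof needs much weaker hypotheses. A \emph{cluster subgroup} is a conjugate of $G_U$, where $U$ is the support of a cluster. It is \emph{principal} if no other cluster subgroup contains it. We call $\Delta$ \emph{prime} if, for each $T\subset S$ with $2\leq|T|<|S|$, some vertex outside $T$ commutes with some but not all elements of $T$.

\begin{thm}\label{T4}
Let $\Delta,\Delta'$ be arbitrary defining graphs, and $q\colon G=G(\Delta)\to G'=G(\Delta')$ a quasi-isometry.
\begin{itemize}
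\item[\rm(i)] There is a constant $D$, depending only on the graphs and the quasi-isometry constants, with the following property. If $G_U$ is principal and $x\in G$, then $q(xG_U)$ is within Hausdorff distance $D$ of a coset $yG'_{U'}$ with $G'_{U'}$ principal.
\item[\rm(ii)] Suppose that $\Delta$ is prime and satisfies {\rm(O)} and {\rm(C)}. For each reflection $r\in G$ there is a unique reflection $\ph(r)\in G'$ such that $q(\gen r)$ is at finite Hausdorff distance from $\gen{\ph(r)}$. The map $\ph$ is injective, and two reflections commute if and only if their images do.
\end{itemize}
\end{thm}

\begin{remark}
We rely on two recent preprints of OpenAI \cite{O1,O2}, which prove the $K(\pi,1)$ conjecture and the parabolic intersection conjecture for all Artin groups. Only their main statements are used; these are recalled in Theorem \ref{quoted}.

Several ideas are borrowed from earlier work. The invariance of supports of top-dimensional cycles is a standard tool \cite{Mo,BKS}. The plan of generating new invariant subspaces from old ones, by coarse intersections and parallel sets, is Huang's \cite{Hu}. The passage from distinguished cyclic subgroups to fundamental domains follows the outline of \cite{Cr}, and our last step uses Crisp's rigidity theorem for dihedral links. What is missing in high dimension is a description of quasiflats and of general centralisers. We replace the first by the decomposition of top-dimensional cycles along clusters (Section \ref{s:cycles}), and the second by a dichotomy for pairs of reflections (Section \ref{s:pairs}).
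\end{remark}

\section{Parabolic subgroups}\label{s:par}

In this section $\Delta$ is arbitrary. We write $\cR$ for the set of reflections, and $Z(E)$ for the centraliser of a subset $E$ of the ambient Artin group. For $T\subset S$, we let $T^\perp$ be the set of $s\in S\setminus T$ with $m_{st}=2$ for all $t\in T$. An \emph{$\infty$-pair} is a set $\{a,b\}\subset S$ with $m_{ab}=\infty$. Objects attached to a second graph $\Delta'$ will carry a prime.

The universal cover $\Sigma$ of the Salvetti complex is a regular cell complex with vertex set $G$, on which $G$ acts freely and cocompactly. It has one cell $(g,T)$ of dimension $|T|$ for each $g\in G$ and each spherical $T$. Every face of $(g,T)$ has the form $(h,U)$ with $U\subset T$ and $h\in gG_T$.

\begin{thm}\label{quoted}
The following hold in every Artin group.
\begin{itemize}
\item[\rm(a)] {\rm\cite{vdL}} The group $G_T$ is the Artin group of the full subgraph on $T$, and $G_T\cap G_U=G_{T\cap U}$.
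\item[\rm(b)] {\rm\cite{BP}} A parabolic subgroup contained in $G_T$ equals $hG_Uh^{-1}$ for some $h\in G_T$ and $U\subset T$.
\item[\rm(c)] {\rm\cite{O2}} Any intersection of parabolic subgroups is parabolic.
\item[\rm(d)] {\rm\cite{O1}} The complex $\Sigma$ is contractible. In particular $G$ is torsion-free.
\end{itemize}
\end{thm}

By (c), each subset $E\subset G$ lies in a smallest parabolic subgroup $\pc(E)$. This subgroup is normalised by $Z(E)$. The \emph{rank} of $gG_Tg^{-1}$ is $|T|$. It is well defined, being the dimension of the span of the roots of the image in $W$. By (b), a proper inclusion of parabolic subgroups strictly increases rank.

\begin{lemma}\label{roots}
Let $r\in\cR$, let $k\neq0$, and let $P,Q$ be parabolic subgroups.
\begin{itemize}
\item[\rm(i)] If $r^k\in Q$ then $r\in Q$. Moreover $Z(r^k)=Z(r)$.
\item[\rm(ii)] If $P\cap Q$ has finite index in $P$ then $P\subset Q$.
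\item[\rm(iii)] If $P$ contains no $\Z^2$, then $P$ is conjugate to a group $G_V$ which is free on $V$. If $P$ is two-ended, it is generated by a unique reflection.
\end{itemize}
\end{lemma}

\begin{proof}
If $r^k\in Q$ then $\gen r\cap Q$ is a nontrivial parabolic subgroup of the rank one group $\gen r$, so equals $\gen r$. If $g$ commutes with $r^k$, this shows that $r\in\gen{grg^{-1}}$. Both $r$ and $grg^{-1}$ have exponent sum $1$, so they are equal. Part (ii) follows because $P$ is generated by reflections. Part (iii) holds because two generators joined by an edge generate a group containing $\Z^2$.
\end{proof}

\begin{lemma}\label{perp}
For $s\in S$ we have $G_{S\setminus\{s\}}\cap sG_{S\setminus\{s\}}s^{-1}=G_{s^\perp}$.
\end{lemma}

\begin{proof}
The left side is a parabolic subgroup $P$ containing $G_{s^\perp}$. Its image in $W$ lies in $W_{S\setminus\{s\}}\cap sW_{S\setminus\{s\}}s$, which is $W_{s^\perp}$ by \cite[Lemma 2.25]{AB}. So $P$ has rank at most $|s^\perp|$, and equality follows.
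\end{proof}

\begin{lemma}\label{tree}
Let $\{a,b\}$ be an $\infty$-pair.
\begin{itemize}
\item[\rm(i)] If $g^{-1}ag$ and $g^{-1}bg$ both lie in $S$, then $g\in G_{\{a,b\}^\perp}$. In particular $Z(\{a,b\})=G_{\{a,b\}^\perp}$.
\item[\rm(ii)] If $r_1,r_2\in\cR$ and $\pc(\{r_1,r_2\})=G$, then $Z(\{r_1,r_2\})$ lies in a proper parabolic subgroup.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the Bass--Serre tree of the splitting of $G$ as the amalgam of $G_{S\setminus\{a\}}$ and $G_{S\setminus\{b\}}$ over $G_{S\setminus\{a,b\}}$, and let $e$ be the base edge. All reflections are elliptic, and all stabilisers are proper parabolic subgroups.

(i) The generators $a$ and $b$ fix opposite endpoints of $e$, and neither fixes $e$. So their fixed trees are disjoint, and $e$ is the bridge between them. Any other pair of generators has a common fixed vertex. Hence conjugation by $g$ preserves the set $\{a,b\}$, and $g$ preserves $e$. Since there are no inversions, $g$ lies in $G_{S\setminus\{a,b\}}$ and commutes with both $a$ and $b$. Lemma \ref{perp} now gives $g\in G_{a^\perp}\cap G_{b^\perp}$.

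(ii) The fixed trees of $r_1$ and $r_2$ are disjoint, and the centraliser fixes the bridge between them.
\end{proof}

We shall use the set-theoretic retraction $\pi_T\colon G\to G_T$ of Charney and Paris \cite{CP}, in the form given in \cite[Proposition 2.3]{BP}. Given a word $s_1^{e_1}\cdots s_k^{e_k}$, let $w_j$ be the shortest element of the coset $W_Ts_1\cdots s_j$ in $W$. Replace the $j$th letter by $t^{e_j}$ if $w_{j-1}s_jw_{j-1}^{-1}=t\in T$, and delete it otherwise. The resulting element of $G_T$ depends only on the element of $G$ represented by the word. The map $\pi_T$ is a homomorphism on the kernel of $G\to W$. The definition gives at once
\begin{equation}\label{eq:retr}
\pi_T(xg)=x\,\pi_T(g)\quad(x\in G_T,\ g\in G),\qquad \pi_T(G_U)\subset G_{T\cap U}.
\end{equation}

The next lemma is essentially the flag property of Godelle and Paris \cite{GP}.

\begin{lemma}\label{helly}
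A finite family of pairwise intersecting cosets $x_iG_{T_i}$ has nonempty intersection.
\end{lemma}

\begin{proof}
A nonempty intersection of such cosets is again such a coset, so by induction it is enough to treat three of them. We may take these to be $G_T$, $A_2$ and $A_3$. Let $z\in A_2\cap A_3$. For $i=2,3$ choose $x_i\in G_T\cap A_i$ and write $z=x_iu_i$ with $u_i\in G_{T_i}$. By \eqref{eq:retr}, $\pi_T(z)=x_i\pi_T(u_i)\in A_i$. So $\pi_T(z)$ lies in all three cosets.
\end{proof}

\begin{lemma}\label{norm}
If $P$ is parabolic, then $P\cdot Z(P)$ has finite index in the normaliser of $P$.
\end{lemma}

\begin{proof}
Let $P=G_T$. The normaliser of $W_T$ in $W$ is a semidirect product $W_T\rtimes N_T$, where the elements of $N_T$ are shortest in their $W_T$-cosets and permute $T$ by conjugation \cite[Section 3.1]{Kr}. So the normaliser of $P$ has a finite index subgroup consisting of elements $g$ whose $N_T$-component commutes with each element of $T$. For such $g$, the definition of $\pi_T$ gives $\pi_T(gx)=\pi_T(g)x$ for all $x\in P$. Apply $\pi_T$ to the identity $gx=(gxg^{-1})g$. We obtain $\pi_T(g)x=(gxg^{-1})\pi_T(g)$. Hence $\pi_T(g)^{-1}g\in Z(P)$.
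\end{proof}

\section{Top-dimensional cycles and clusters}\label{s:cycles}

From now on $q\colon G\to G'$ is a quasi-isometry of Artin groups, with quasi-inverse $\bar q$. A constant or a finite set is \emph{uniform} if it depends only on $\Delta$, $\Delta'$ and the quasi-isometry constants. We write $\cN_D$ for the $D$-neighbourhood. For subgroups $H<G$ and $H'<G'$, we write $H\sim H'$ if $q(H)$ and $H'$ are at finite Hausdorff distance. Note that a coset $xH$ is at finite Hausdorff distance from $xHx^{-1}$.

We recall two elementary facts about subgroups $H,K$ of a finitely generated group \cite[Section 2]{MSW}. First, for each $D$ there is $D'$ such that
\begin{equation}\label{eq:int}
\cN_D(H)\cap\cN_D(K)\subset\cN_{D'}(H\cap K).
\end{equation}
Second, $H$ lies in a bounded neighbourhood of $K$ if and only if $H\cap K$ has finite index in $H$.

\begin{lemma}\label{sim}
\leavevmode
\begin{itemize}
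\item[\rm(i)] If $H\sim H'$ and $K\sim K'$, then $H\cap K\sim H'\cap K'$.
\item[\rm(ii)] If $H\sim H'$ and $H$ is finitely generated, then $H'$ is finitely generated and quasi-isometric to $H$. If $H=1$ then $H'=1$.
\item[\rm(iii)] If $P\sim P'$ and $Q\sim Q'$, where all four groups are parabolic, then $P\subset Q$ if and only if $P'\subset Q'$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:int}. A subgroup is finitely generated if and only if it is coarsely connected, and a coarse equivalence of finitely generated groups is a quasi-isometry. Together with torsion-freeness this gives (ii). Part (iii) follows from Lemma \ref{roots}(ii).
\end{proof}

Thus a parabolic subgroup $P$ has at most one parabolic subgroup $P'$ with $P\sim P'$. When it exists we call it the \emph{partner} of $P$.

\subsection{The cycle carried by a flat}

All chains have coefficients in $\Z/2\Z$ and may be infinite. The complexes we use are $\Sigma'$, the standard cubulation of $\R^n$, and products of $\R^{n-1}$ with a union of finitely many rays at a point. They have bounded geometry and are uniformly contractible; for $\Sigma'$ this is Theorem \ref{quoted}(d).

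The usual induction on skeleta gives the following (see \cite{KK,Mo}). Let $\psi$ be a proper, coarsely Lipschitz map from the vertices of a subcomplex of one such complex, with the restricted metric, to another such complex. Then $\psi$ induces a chain map $\psi_\#$ which sends each cell into a bounded neighbourhood of the image of its vertices. Maps at bounded distance induce chain maps which are chain homotopic, by a homotopy of the same bounded kind. The bounds depend only on the moduli of the maps.

\begin{lemma}\label{cycle}
Let $\psi\colon\Z^n\to G'$ be a coarse embedding. Then $\dim\Sigma'\geq n$. If $\dim\Sigma'=n$, then $[\psi]:=\psi_\#[\R^n]$ is the only nonzero $n$-cycle supported in a bounded neighbourhood of $\psi(\Z^n)$. The Hausdorff distance between its support and $\psi(\Z^n)$ is bounded in terms of the moduli of $\psi$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a subcomplex of $\Sigma'$ which contains the image of $\psi_\#$ and lies in a bounded neighbourhood of $\psi(\Z^n)$. Let $\chi$ be a coarse inverse of $\psi$ defined on the vertices of $\Omega$. Since $\R^n$ has no cells of dimension $n+1$, the chain homotopy between $\chi_\#\psi_\#$ and the identity gives $\chi_\#[\psi]=[\R^n]$. So $[\psi]\neq0$, and every point of $\R^n$ is near the $\chi$-image of the support of $[\psi]$. This proves the first and last statements.

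Suppose that $\dim\Sigma'=n$, and let $z$ be an $n$-cycle supported near $\psi(\Z^n)$. Enlarge $\Omega$ to contain it. The chain homotopy between $\psi_\#\chi_\#$ and the inclusion gives $z=\psi_\#\chi_\#z$. The only $n$-cycles in $\R^n$ are $0$ and $[\R^n]$, so $z$ is $0$ or $[\psi]$.
\end{proof}

For spherical $T$, let $z_T$ be the square of the Garside element of $G_T$. It is central in $G_T$ and maps trivially to $W$. Its positive expression crosses each wall of $W_T$ twice, so $\pi_{\{t\}}(z_T)$ equals $t^2$ for $t\in T$ and $1$ for $t\notin T$.

Let $n$ be the dimension of $G$, and let $\tau=(t_1,\dots,t_n)$ be an ordering of a top simplex. The elements $z_{\{t_1,\dots,t_j\}}$, for $1\leq j\leq n$, commute. By the values just computed, they form a basis of a free abelian group $A_\tau\cong\Z^n$. For $x\in G$, the map $a\mapsto q(xa)$ is a coarse embedding of $A_\tau$ in $G'$ with uniform moduli. By Lemma \ref{cycle} and symmetry, $G'$ also has dimension $n$. We denote the cycle of this embedding by $[x,\tau]$.

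\subsection{Blocks}

A \emph{block} of $\Sigma'$ is specified by a cluster $\cK'$ of $\Delta'$, with support $U'$, and a coset $yG'_{U'}$. It consists of the cells $(g,T)$ with $T\in\cK'$ and $g\in yG'_{U'}$. The blocks partition the $n$-cells.

Two $n$-cells $(g_1,T_1)$ and $(g_2,T_2)$ with a common face of dimension $n-1$ lie in the same block. Indeed $T_1$ and $T_2$ are equal or adjacent, and $g_1G'_{T_1}$ meets $g_2G'_{T_2}$. It follows that the restriction of an $n$-cycle to a block is a cycle. By the uniqueness in Lemma \ref{cycle}, \emph{each cycle $[\psi]$ is supported in a single block}. Let $\beta(x,\tau)$ be the block supporting $[x,\tau]$.

\begin{prop}\label{block}
Let $\cK$ be a cluster of $\Delta$ with support $U$. As $\tau$ ranges over the orderings of members of $\cK$, the block $\beta(x,\tau)$ depends only on the coset $xG_U$.
\end{prop}

\begin{proof}
Any two such orderings are connected by moves of two kinds: exchanging two consecutive entries, and replacing the last entry. If $\tau_1,\tau_2$ differ by one move, then the given bases of $A_{\tau_1}$ and $A_{\tau_2}$ differ in only one element. So $A_{\tau_1}=B\times\gen{z_1}$ and $A_{\tau_2}=B\times\gen{z_2}$ with $B\cong\Z^{n-1}$.

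If $A_{\tau_1}\cap A_{\tau_2}\neq B$, this intersection has finite index in both groups. Then $[x,\tau_1]=[x,\tau_2]$ by Lemma \ref{cycle}.

Suppose that $A_{\tau_1}\cap A_{\tau_2}=B$. Let $\Lambda$ be the product of $\R^{n-1}$ with the union of two lines crossing at a point. Its vertex set is naturally identified with $A_{\tau_1}\cup A_{\tau_2}$. By \eqref{eq:int}, points of the two groups which are close in $G$ are both close to $B$. Hence $a\mapsto q(xa)$ is a coarse embedding of this vertex set in $G'$.

The complex $\Lambda$ consists of four half-spaces with a common boundary. Let $c_1,\dots,c_4$ be the images of their fundamental chains, numbered so that $c_1+c_2=[x,\tau_1]$ and $c_3+c_4=[x,\tau_2]$. For $i\neq j$, the sum $c_i+c_j$ is the cycle of a coarse embedding of $\Z^n$. So it is nonzero and lies in a single block. For distinct $i,j,k$ we have
\[
(c_i+c_j)+(c_j+c_k)=c_i+c_k ,
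\]
which forces $c_i+c_j$ and $c_j+c_k$ to lie in the same block. Applying this twice gives $\beta(x,\tau_1)=\beta(x,\tau_2)$.

Thus $\beta(x,\tau)$ is independent of $\tau$. Given $t\in U$, choose $\tau$ with first entry $t$. Then $t$ centralises $A_\tau$, so $xtA_\tau$ is at Hausdorff distance at most $1$ from $xA_\tau$. Hence $[xt,\tau]=[x,\tau]$, and the Proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{T4}(i)}

By Lemma \ref{cycle}, $q(x)$ is uniformly close to the support of $[x,\tau]$. So Proposition \ref{block} provides a uniform $D$ with the following property: for each cluster support $U$ and each $x\in G$, we have $q(xG_U)\subset\cN_D(yG'_{U'})$ for some cluster support $U'$ and some $y$. The same holds for $\bar q$.

Suppose that $G_U$ is principal, and put $P=xG_Ux^{-1}$. We have $\bar q(yG'_{U'})\subset\cN_D(x_1G_{U_1})$ for some $x_1$ and some cluster support $U_1$. Therefore $xG_U$ lies in a uniform neighbourhood of $x_1G_{U_1}$, and we may choose $x_1$ uniformly close to $x$. By Lemma \ref{roots}(ii) we get $P\subset x_1G_{U_1}x_1^{-1}$, and equality holds because $P$ is principal. The cosets $xG_U=Px$ and $x_1G_{U_1}=Px_1$ are then at uniform Hausdorff distance. It follows that $q(xG_U)$ and $yG'_{U'}$ are at uniform Hausdorff distance.

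It remains to see that $P'=yG'_{U'}y^{-1}$ is principal. Let $Q'\supset P'$ be principal. By what we have just proved, applied to $\bar q$, it is the partner of a cluster subgroup $Q$. By Lemma \ref{sim}(iii), $Q\supset P$. So $Q=P$ and $Q'=P'$. \qed

\section{Reflections and their centralisers}\label{s:refl}

The following statement contains Theorem \ref{T4}(ii).

\begin{prop}\label{phi}
Suppose that $\Delta$ is prime and satisfies {\rm(O)} and {\rm(C)}. There is an injection $\ph\colon\cR\to\cR'$ with $\gen r\sim\gen{\ph(r)}$ for all $r$, and it has the following properties.
\begin{itemize}
\item[\rm(i)] The set $\ph(\cR)$ is invariant under conjugation in $G'$.
\item[\rm(ii)] For each $r\in\cR$, the elements $q(x)^{-1}\ph(xrx^{-1})q(x)$, with $x\in G$, lie in a finite set. This set is uniform once $r$ is fixed.
\item[\rm(iii)] $Z(E)\sim Z(\ph(E))$ for every finite set $E\subset\cR$.
\item[\rm(iv)] Two reflections commute if and only if their images do.
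\end{itemize}
\end{prop}

\begin{proof}
Let $\cS$ and $\cS'$ be the sets of finite intersections of principal subgroups of $G$ and of $G'$. They consist of parabolic subgroups and are invariant under conjugation. By Theorem \ref{T4}(i) and Lemma \ref{sim}, every $P\in\cS$ has a partner $P'$, and $P\mapsto P'$ is a bijection $\cS\to\cS'$ which respects intersections.

Let $G_T$ be a nontrivial member of $\cS$ of least rank. By (C), $T\neq S$. Suppose that $|T|\geq2$, and choose $v\notin T$ which commutes with some but not all elements of $T$. Then $G_T\cap vG_Tv^{-1}$ is a nontrivial member of $\cS$, so it equals $G_T$. By Lemma \ref{perp} we get $T\subset v^\perp$, a contradiction. Hence $|T|=1$, and by (O) we have $\gen r\in\cS$ for every reflection $r$.

The partner of $\gen r$ is two-ended, so it is generated by a unique reflection $\ph(r)$. The map $\ph$ is injective by Lemma \ref{sim}(iii). Its image is the set of reflections $r'$ with $\gen{r'}\in\cS'$, which proves (i).

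We claim that, for fixed $P\in\cS$, the subgroups $q(x)^{-1}(xPx^{-1})'q(x)$ lie in a uniform finite set. If $P=G_U$ is principal, we may take $y$ within distance $D$ of $q(x)$ in Theorem \ref{T4}(i). The subgroup in question is then $uG'_{U'}u^{-1}$ with $u$ of length at most $D$. The claim passes from $P$ to $gPg^{-1}$, because $q(x)^{-1}q(xg)$ has bounded length. It also passes to finite intersections. This proves the claim, and hence (ii).

If $x\in Z(r)$, then (ii) shows that $q(x)^{-1}\ph(r)q(x)$ lies in a finite set. So $q(Z(r))$ lies in finitely many right cosets of $Z(\ph(r))$, and therefore in a bounded neighbourhood of this group. The claim is also valid for $\bar q$ and $\cS'$, which gives the opposite inclusion. Thus $Z(r)\sim Z(\ph(r))$, and (iii) follows from Lemma \ref{sim}(i).

By Lemma \ref{roots}(i), a reflection $r_1$ commutes with $r$ if and only if $\gen{r_1}$ lies in a bounded neighbourhood of $Z(r)$. So (iii) implies (iv).
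\end{proof}

\section{Free pairs}\label{s:pairs}

In this section and the next, $\Delta$ is an EOC graph and $\Delta'$ is not complete. Our aim here is to show that all parabolic subgroups of small rank have partners.

\begin{defn}[Free pair]
A \emph{free pair} in $G$ is a set $xXx^{-1}$, where $X$ is an $\infty$-pair and $x\in G$. Free pairs $xXx^{-1}$ and $xYx^{-1}$ are called \emph{neighbours} if $Y\subset X^\perp$.
\end{defn}

\begin{lemma}\label{ext}
\leavevmode
\begin{itemize}
\item[\rm(i)] The graph $\Delta$ is prime.
\item[\rm(ii)] If $T\subset S$ and $|T|\leq6$, then $G_T=\bigcap_YZ(Y)$, where $Y$ ranges over the $\infty$-pairs contained in $T^\perp$. In particular $G$ has trivial centre.
\item[\rm(iii)] If $X$ is an $\infty$-pair, then $X^\perp$ spans a graph which has at least two vertices and is not a join.
\item[\rm(iv)] Every reflection belongs to a free pair, and any two free pairs are connected by a chain of neighbours.
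\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $2\leq|T|<|S|$ and that each vertex outside $T$ commutes with all or none of $T$. Take distinct $s,t\in T$ and a vertex $u\notin T$. By (E) there are vertices $v_1,v_2$ which commute with $s$ but not with $t$, such that $m_{uv_1}=2$ and $m_{uv_2}=\infty$. Both must lie in $T$, and then $u$ gives a contradiction.

(ii) Let $u\notin T$. By (E) there is $v\in T^\perp$ with $m_{uv}=\infty$, and then $w\in T^\perp$ with $m_{vw}=\infty$. So $u\notin\{v,w\}^\perp$. Thus $T=\bigcap_YY^\perp$, and we conclude by Lemma \ref{tree}(i) and Theorem \ref{quoted}(a). The statement about the centre is the case $T=\emptyset$.

(iii) By (E), the set $X^\perp$ is nonempty, and for any $u,v\in X^\perp$ there is $w\in X^\perp$ with $m_{uw}=m_{vw}=\infty$.

(iv) By (E), each generator lies in an $\infty$-pair, and any two $\infty$-pairs have a common neighbour. So for fixed $x$ the pairs $xXx^{-1}$ are connected to one another. For $s\in S$ there is an $\infty$-pair $X\subset s^\perp$, and for this pair $xXx^{-1}=(xs)X(xs)^{-1}$. Since $S$ generates $G$, the statement follows.
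\end{proof}

By part (i), the map $\ph$ of Proposition \ref{phi} is defined. For a free pair $X$ we put
\[
P_X=\pc(\ph(X)).
\]
A priori this may be any parabolic subgroup of rank at least $2$ in $G'$.

\begin{lemma}\label{dich}
Each free pair $X$ is of exactly one of the following types:
\begin{description}
\item[\rm(I)] $Z(P_X)$ has finite index in $Z(\ph(X))$;
\item[\rm(II)] $Z(P_X)=1$, and $P_X\cap Z(\ph(X))$ has finite index in $Z(\ph(X))$.
\end{description}
\end{lemma}

\begin{proof}
We may assume that $X\subset S$. Put $H=Z(\ph(X))$. Then $H\sim Z(X)=G_{X^\perp}$, so $H$ is finitely generated and quasi-isometric to $G_{X^\perp}$. An Artin group whose graph has at least two vertices and is not a join is acylindrically hyperbolic \cite{CMW}. The asymptotic cones of a finitely generated acylindrically hyperbolic group have cut points \cite{Si}. By Lemma \ref{ext}(iii), the group $H$ is therefore not virtually cyclic, and its asymptotic cones have cut points.

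Put $H_1=P_X\cap H$ and $H_2=Z(P_X)$. These are commuting subgroups of $H$. Since $H$ normalises $P_X$, Lemma \ref{norm} shows that $H_1H_2$ has finite index in $H$.

Suppose that $H_1$ and $H_2$ are both nontrivial, and hence infinite. If $H_1\cap H_2=1$, then $H_1H_2$ is a direct product of two infinite finitely generated groups. Otherwise it has a central infinite cyclic subgroup. In neither case do its asymptotic cones have cut points; for the second case see \cite[Section 6]{DS}. So exactly one of $H_1,H_2$ is trivial.
\end{proof}

\begin{lemma}\label{typeI}
If $X$ is of type {\rm(I)}, then $Z(P_X)$ is parabolic and contains every reflection in $Z(\ph(X))$.
\end{lemma}

\begin{proof}
Again assume that $X\subset S$. A reflection in $Z(\ph(X))$ has a nonzero power in $Z(P_X)$, and so centralises $P_X$ by Lemma \ref{roots}(i). In particular $P_X\subset Z(\ph(X^\perp))$. By Proposition \ref{phi}(iii) and Lemma \ref{ext}(ii),
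\[
G_X=Z(X^\perp)\sim Z(\ph(X^\perp)).
\]
So $Z(\ph(X^\perp))$ is quasi-isometric to a free group, and contains no $\Z^2$. Hence $P_X$ is conjugate to a group $G'_V$, where $|V|\geq2$ and any two elements of $V$ form an $\infty$-pair. By Lemma \ref{tree}(i), the centraliser of $G'_V$ is $G'_{V^\perp}$.
\end{proof}

\begin{prop}\label{partners}
Every free pair is of type {\rm(I)}. Consequently $xG_Tx^{-1}$ has a partner whenever $x\in G$ and $|T|\leq6$.
\end{prop}

\begin{proof}
Let $X$ and $Y$ be neighbours, with $Y$ of type (I). By Lemma \ref{typeI}, the group $Z(P_Y)$ is parabolic and contains $\ph(X)$, so it contains $P_X$. Thus $Z(P_X)$ contains $P_Y\neq1$, and $X$ is of type (I) as well. By Lemma \ref{ext}(iv), all free pairs are of the same type.

Suppose that they are all of type (II). If $X$ and $Y$ are neighbours, then each element of $\ph(Y)$ has a nonzero power in $P_X$, and hence lies in $P_X$. So $P_Y\subset P_X$, and by symmetry $P_Y=P_X$. Therefore all the groups $P_X$ are equal to one group $P$, and $P=\pc(\ph(\cR))$.

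By Proposition \ref{phi}(i) the group $P$ is normal, so $P=G'_V$ for some $V\subset S'$. By Lemma \ref{perp}, any generator outside $V$ centralises $P$. Since $Z(P)=1$, we get $P=G'$. Now take neighbours $X$ and $Y$. As $\Delta'$ has an $\infty$-pair and $P_X=G'$, Lemma \ref{tree}(ii) places $\ph(Y)$ in a proper parabolic subgroup. This contradicts $P_Y=G'$.

So every free pair $Y$ is of type (I), and the parabolic subgroup $Z(Y)$ has the partner $Z(P_Y)$. By Lemma \ref{ext}(ii), $xG_Tx^{-1}$ is a finite intersection of such subgroups. It has a partner by Lemma \ref{sim}(i) and Theorem \ref{quoted}(c).
\end{proof}

\section{Chambers}\label{s:chambers}

We think of an element $x\in G$ as a chamber, with walls the reflections $xsx^{-1}$, $s\in S$. In this section we show that $\ph$ sends the walls of a chamber to the walls of a chamber.

\begin{prop}\label{chamber}
For each $x\in G$ there are a unique element $f(x)\in G'$ and a unique injection $\sigma_x\colon S\to S'$ such that
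\begin{equation}\label{eq:chamber}
\ph(xsx^{-1})=f(x)\,\sigma_x(s)\,f(x)^{-1}\qquad\text{for all }s\in S.
\end{equation}
The map $\sigma_x$ sends $\infty$-pairs to $\infty$-pairs, and $f$ is at uniformly bounded distance from $q$.
\end{prop}

\begin{proof}
For existence and uniqueness we may take $x=1$, after replacing $q$ by the map $g\mapsto q(xg)$. For $|T|\leq6$, write $P(T)$ for the partner of $G_T$. Say that $g\in G'$ \emph{standardises} a set $T\subset S$ if $g^{-1}\ph(T)g\subset S'$.

\medskip\noindent\emph{Step 1. Let $T=\{a,b,c\}$ have all three labels infinite, and let $P(T)=hG'_Vh^{-1}$. Then $G'_V$ is free on $V$, and some element of $hG'_V$ standardises $T$.}

The group $P(T)$ is quasi-isometric to a free group, so $G'_V$ is free on $V$ by Lemma \ref{roots}(iii). Hence $P(T)$ acts on the Cayley tree with vertex set $hG'_V$. By Theorem \ref{quoted}(b), each of $P(\{a,b\})$, $P(\{a,c\})$ and $P(\{b,c\})$ has the form $kG'_Uk^{-1}$ with $k\in hG'_V$ and $U\subset V$. The minimal invariant subtree of such a group has vertex set $kG'_U$.

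These three subtrees meet pairwise, since they share in pairs the axes of $\ph(a)$, $\ph(b)$ and $\ph(c)$. So they have a common vertex $g$, and conjugation by $g^{-1}$ takes each of the three groups to one of the form $G'_U$. The same is then true of their pairwise intersections, which are $\gen{\ph(a)}$, $\gen{\ph(b)}$ and $\gen{\ph(c)}$. Thus $g$ standardises $T$.

\medskip\noindent\emph{Step 2. Every nonempty $T\subset S$ with $|T|\leq4$ can be standardised.}

By (E), there is an $\infty$-pair $\{c,d\}$ disjoint from $T$ with $m_{tc}=m_{td}=\infty$ for all $t\in T$. Put $Q=P(T\cup\{c,d\})=hG'_Vh^{-1}$. For each $t\in T$ we have $P(\{t,c,d\})\subset Q$. By Theorem \ref{quoted}(b) and Step 1, there is $g_t\in hG'_V$ which standardises $\{t,c,d\}$, and $g_t^{-1}\ph(\{c,d\})g_t$ is an $\infty$-pair.

For $s,t\in T$, Lemma \ref{tree}(i) shows that $g_sg_t^{-1}$ centralises $\ph(c)$ and $\ph(d)$. This element also lies in $Q$. But
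\[
1=G_{T\cup\{c,d\}}\cap G_{\{c,d\}^\perp}\sim Q\cap Z(\ph(\{c,d\})),
\]
so $g_s=g_t$. This common element standardises $T$.

\medskip\noindent\emph{Step 3. Exactly one element standardises $S$.}

Let $Y$ be an $\infty$-pair of $\Delta$, and let $K_Y$ be the set of elements which standardise it. By (E) and Step 1, some $g$ conjugates $\ph(Y)$ to an $\infty$-pair $Y'$ of $\Delta'$. By Lemma \ref{tree}(i) we have $K_Y=gG'_{Y'^\perp}$, and all elements of $K_Y$ induce the same bijection $Y\to Y'$.

The cosets $K_Y$ meet pairwise by Step 2, so they have a common element by Lemma \ref{helly}. Every generator lies in an $\infty$-pair, so this element standardises $S$. Any two such elements differ by an element of $Z(\ph(S))$. This group is trivial, since $1=Z(S)\sim Z(\ph(S))$.

\medskip
This defines $f(x)$ and $\sigma_x$, and shows that $\sigma_x(S)$ has trivial centraliser. The element $u=q(x)^{-1}f(x)$ satisfies
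\[
u\,\sigma_x(s)\,u^{-1}=q(x)^{-1}\ph(xsx^{-1})q(x)\qquad(s\in S).
\]
So $u$ is determined by $\sigma_x$ and the right-hand sides. By Proposition \ref{phi}(ii), these data range over a uniform finite set.
\end{proof}

We can now identify the partners found in Proposition \ref{partners}. For $|T|\leq6$, put $V_x(T)=\bigcap_Y\sigma_x(Y)^\perp$, where $Y$ ranges over the $\infty$-pairs in $T^\perp$. By Lemma \ref{ext}(ii), Proposition \ref{phi}(iii) and Lemma \ref{tree}(i),
\begin{equation}\label{eq:partner}
xG_Tx^{-1}\ \sim\ f(x)\,G'_{V_x(T)}\,f(x)^{-1},\qquad\text{and}\qquad \sigma_x(T)\subset V_x(T).
\end{equation}

\begin{prop}\label{lines}
The map $\sigma=\sigma_x$ is independent of $x$ and is a bijection $S\to S'$. It preserves each of the three conditions $m_{st}=2$, $3\leq m_{st}<\infty$ and $m_{st}=\infty$. The map $f$ is a bijection, and sends each coset $x\gen s$ onto $f(x)\gen{\sigma(s)}$.
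\end{prop}

\begin{proof}
\emph{Step 1. If $y\in x\gen s$, then $f(y)\in f(x)\gen{\sigma_x(s)}$, and $\sigma_y$ agrees with $\sigma_x$ on $\{s\}\cup s^\perp$.}

For $t\in\{s\}\cup s^\perp$ we have $yty^{-1}=xtx^{-1}$. So $u=f(x)^{-1}f(y)$ conjugates $\sigma_y(t)$ to $\sigma_x(t)$. By Lemma \ref{tree}(i), $u$ lies in $G'_{\sigma_x(Y)^\perp}$ for each $\infty$-pair $Y\subset s^\perp$. Hence $u\in G'_{V_x(\{s\})}$. This group is two-ended by \eqref{eq:partner}, so it equals $\gen{\sigma_x(s)}$. In particular $u$ commutes with each $\sigma_x(t)$ under consideration, and Step 1 follows.

\medskip
We draw two consequences. First, $f(G)\subset f(1)G'_{S_0}$, where $S_0=\bigcup_x\sigma_x(S)$. Since $f(G)$ is coarsely dense, $G'_{S_0}$ has finite index, and so $S_0=S'$ by Lemma \ref{roots}(ii). By Proposition \ref{phi}(i) we conclude that $\ph(\cR)=\cR'$. By Lemma \ref{sim}(iii), $\ph$ therefore restricts to a bijection between the reflections of a parabolic subgroup and those of its partner.

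Second, let $T=\{s,t\}$ and $V=V_x(T)$. By Step 1, \eqref{eq:partner} and the uniqueness of partners, induction on word length gives
\[
f(y)\in f(x)G'_V\quad\text{and}\quad V_y(T)=V\qquad\text{for all }y\in xG_T.
\]
So if $|V|=2$, then $\sigma_y(T)=\sigma_x(T)$, and Step 1 shows that $\sigma_y(t)=\sigma_x(t)$ for all $y\in x\gen s$. The next two steps prove that $|V|=2$ whenever $m_{st}\neq2$.

\medskip\noindent\emph{Step 2. If $3\leq m_{st}<\infty$, then $V$ spans a single edge, with label at least $3$.}

In the dihedral Artin group $G_T$, distinct reflections do not commute, and the centraliser of a reflection is $\Z^2$ \cite[Lemma 7]{Cr}. By Proposition \ref{phi}(iv), no two elements of $V$ commute. So $G'_V$ is of large type. It is quasi-isometric to the one-ended group $G_T$, so $V$ spans a connected graph.

If $|V|\geq3$, this graph has a vertex of valence at least $2$. The centraliser of such a vertex in $G'_V$ contains a nonabelian free group \cite[proof of Lemma 9(ii)]{Cr}. But by Proposition \ref{phi}(iii) and Lemma \ref{sim}, this centraliser is quasi-isometric to $\Z^2$. This contradiction proves Step 2.

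\medskip
It follows that \emph{$f$ is injective on each coset $x\gen s$}. Indeed, by (O) there is $t$ with $3\leq m_{st}<\infty$. For $y\in x\gen s$ we have $\ph(yty^{-1})=f(y)\sigma_x(t)f(y)^{-1}$, and the reflections $yty^{-1}$ are distinct by Lemma \ref{roots}(i).

\medskip\noindent\emph{Step 3. If $m_{st}=\infty$, then $|V|=2$ and $f$ maps $x\gen s$ onto $f(x)\gen{\sigma_x(s)}$.}

The group $G'_V$ is quasi-isometric to the free group $G_T$, so it is free on $V$. Let $I$ be the bipartite tree whose vertices are the \emph{points} $y\in xG_T$ and the \emph{lines} $y\gen v$, with $v\in T$, a point being joined to each line which contains it. Define $I'$ in the same way from $f(x)G'_V$ and $V$. The lines of $I$ correspond bijectively to the reflections of $xG_Tx^{-1}$, by $y\gen v\mapsto yvy^{-1}$. The same holds for $I'$.

By Step 1, the assignments $y\mapsto f(y)$ and $y\gen v\mapsto f(y)\gen{\sigma_y(v)}$ define a graph morphism $I\to I'$, which on lines is given by $\ph$. It is locally injective at points because $\sigma_y$ is injective, and at lines by the preceding paragraph. So it embeds $I$ as a subtree of $I'$. This subtree contains every line of $I'$. Each point of $I'$ is adjacent to $|V|\geq2$ lines, so the subtree is the whole of $I'$. Thus $I\to I'$ is an isomorphism, which proves Step 3.

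\medskip
Steps 1--3 show that $\sigma_{xs}=\sigma_x$ for all $x$ and $s$. So $\sigma$ is constant, and $\sigma(S)=S_0=S'$. The three conditions on labels are preserved by Proposition \ref{phi}(iv), Step 2 and Proposition \ref{chamber} respectively. Every generator $s$ lies in an $\infty$-pair, so Step 3 gives $f(x\gen s)=f(x)\gen{\sigma(s)}$ for all $x$ and $s$. In particular $f$ is onto. Finally, if $f(x)=f(y)$, then \eqref{eq:chamber} shows that $x^{-1}y$ centralises $S$, so $x=y$.
\end{proof}

\section{Quasi-isometries and commensurators -- Theorems \ref{T1} and \ref{T2}}

For an edge $\{s,t\}$ with label $m\geq3$, let $L_{st}$ be the graph whose vertices are the cosets of $\gen s$ and of $\gen t$ in $G_{\{s,t\}}$, with one edge joining $g\gen s$ to $g\gen t$ for each $g\in G_{\{s,t\}}$. We use two results of Crisp. The graph $L_{st}$ has girth $2m$ \cite[Lemma 39]{Cr}. An automorphism of $L_{st}$ which fixes the vertices $\gen s$ and $\gen t$ is either the identity or is induced by $\ep$ \cite[Proposition 40]{Cr}.

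\subsection{Proof of Theorem \ref{T1}}

Let $f$ and $\sigma$ be as in Section \ref{s:chambers}. Suppose that $3\leq m_{st}<\infty$, and let $x\in G$. By Proposition \ref{lines}, the map $g\mapsto f(x)^{-1}f(xg)$ is a bijection from $G_{\{s,t\}}$ to $G'_{\{\sigma(s),\sigma(t)\}}$, and it induces an isomorphism $L_{st}\to L'_{\sigma(s)\sigma(t)}$. Comparing girths, we find that the two labels are equal. Hence $\sigma$ is a label preserving isomorphism $\Delta\to\Delta'$.

By Crisp's second result, the bijection above is the restriction of $\sigma$ or of $\sigma\ep$. By (O), each generator lies on such an edge. So there are signs $\eta(x,s)=\pm1$ such that
\[
f(xs^j)=f(x)\,\sigma(s)^{\eta(x,s)j}\qquad\text{for all }j\in\Z,
\]
and $\eta(x,s)=\eta(x,t)$ whenever $3\leq m_{st}<\infty$. Using (O) once more, we see that $\eta(x,s)$ is independent of $s$. The displayed formula shows that $\eta(xs,s)=\eta(x,s)$, so the sign is also independent of $x$. Thus $f(x)=f(1)\,\sigma\ep^i(x)$ for some $i\in\{0,1\}$. By Proposition \ref{chamber}, this map is at uniformly bounded distance from $q$.

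For uniqueness, suppose that $q$ is at bounded distance from a map $h(x)=g\cdot\sigma_1\ep^j(x)$ of the stated form. Then $\gen{xsx^{-1}}\sim\gen{h(x)\sigma_1(s)h(x)^{-1}}$ for all $x$ and $s$. So $h$ and $\sigma_1$ satisfy \eqref{eq:chamber}, and $h=f$ by Proposition \ref{chamber}. \qed

\subsection{Proof of Theorem \ref{T2}}

By (E), the graph $\Delta$ is not complete, so Theorem \ref{T1} applies with $\Delta'=\Delta$. We let $(g,\alpha)\in\widehat G$ act on $G$ by $x\mapsto g\alpha(x)$. This action is faithful and transitive, with finite stabilisers. We write $\lambda_h$ for left translation by $h$.

\paragraph{(i)} The image of $(g,\alpha)$ in $\Aut(G)$ is $x\mapsto g\alpha(x)g^{-1}$, which is at bounded distance from $x\mapsto g\alpha(x)$. So Theorem \ref{T1} says that the composite $\widehat G\to\QI(G)$ is an isomorphism. It is therefore enough to show that the last two maps are injective.

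Let $\theta\colon H_1\to H_2$ be an isomorphism between finite index subgroups, at bounded distance from the identity. For $h\in H_1$, the identity $\theta(hx)=\theta(h)\theta(x)$ shows that $\lambda_{\theta(h)}$ is at bounded distance from $\lambda_h$. By the uniqueness in Theorem \ref{T1}, $\theta(h)=h$. So $\Comm(G)\to\QI(G)$ is injective. An automorphism of $G$ which is trivial in $\Comm(G)$ is at bounded distance from the identity, so the same argument with $H_1=G$ shows that it is trivial.

\paragraph{(ii)} Let $q\colon H\to G$ be a quasi-isometry. The maps $q\lambda_h\bar q$, for $h\in H$, are quasi-isometries of $G$ with constants independent of $h$. So each lies within a fixed distance $D$ of a unique element $\rho(h)\in\widehat G$. By uniqueness, $\rho$ is a homomorphism. The distance between $\rho(h)(q(1))$ and $q(h)$ is bounded independently of $h$. Hence the kernel of $\rho$ is bounded, and so finite. Also $\rho(H)$ has a coarsely dense orbit in $G$, and so has finite index in $\widehat G$. \qed

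\section{Examples of EOC graphs -- Theorem \ref{T3}}

Put $p=\mu(2)$ and $L=\log N/\log(1/p)$, so that $0<p<1$ and $p^L=1/N$. We say that an event is \emph{typical} if its probability tends to $1$.

The edges labelled $2$ form an Erd\H os--R\'enyi graph with edge probability $p$, and the edges with odd labels form one with another fixed positive edge probability. For fixed edge probability in $(0,1)$, such a graph is typically connected and has no nontrivial automorphism. For edge probability $p$, its clique number is typically $(2+o(1))L$. See \cite{Bo} for these facts. So (O) is typical, as is $\Aut(\Delta_N)=1$. Moreover, for each $\delta>0$, the dimension $n$ of $G(\Delta_N)$ is typically at least $(2-\delta)L$.

\paragraph{Condition (E)} Let $\kappa=\min\{\mu(2),\mu(\infty)\}$. For given $A$ and $B$, the remaining vertices satisfy the requirement independently, each with probability at least $\kappa^7$. So (E) fails with probability $O\bigl(N^7(1-\kappa^7)^{N-7}\bigr)$.

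\paragraph{The dimension} By the classification of finite Coxeter groups, the non-commuting pairs in a spherical set form a forest in which each vertex has valence at most $3$. There are at most $d^d$ forests on $d$ given vertices, and each has fewer than $d$ edges. So the expected number of spherical sets of cardinality $d$ is at most
\begin{equation}\label{eq:count}
N^d\,d^d\,p^{\binom d2-d}=\bigl(N\,d\,p^{(d-3)/2}\bigr)^d.
\end{equation}
For $d=\lceil(2+\delta)L\rceil$ this tends to $0$. Hence $n=(2+o(1))L$ typically.

\paragraph{Condition (C)} Choose $\theta\in(0,\frac12)$ so small that $(4e/\theta)^\theta\leq p^{-1/4}$. Put $\delta=\theta/12$ and $h=\lceil\theta L\rceil$. We may assume that $N$ is large and that $(2-\delta)L\leq n\leq3L$.

Suppose that some cluster has support $S$, and let $T_0$ be a member of it. If $T_0\subset U\subsetneq S$, there is a chain of adjacent top simplices which starts at $T_0$ and eventually leaves $U$. The first simplex of the chain not contained in $U$ has exactly one vertex outside $U$. This vertex commutes with at least $n-4$ elements of $U$. Repeating this, we find distinct vertices $v_1,\dots,v_h\notin T_0$ such that each $v_i$ commutes with at least $n-4$ elements of $T_0\cup\{v_1,\dots,v_{i-1}\}$.

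Fix an integer $d$ with $(2-\delta)L\leq d\leq3L$. We bound the expected number of configurations $(T_0,v_1,\dots,v_h)$ of this kind, with $T_0$ spherical of cardinality $d$ and with $d$ in place of $n$. The conditions on $T_0$ and on the various $v_i$ concern disjoint sets of pairs. So by \eqref{eq:count} the expectation is at most
\[
\bigl(N\,d\,p^{(d-3)/2}\bigr)^d\ \prod_{i=1}^hN\binom{d+i-1}{d-4}p^{d-4}.
\]
We have $N\,d\,p^{(d-3)/2}\leq3Lp^{-3/2}N^{\delta/2}\leq N^\delta$, so the first factor is at most $N^{3\delta L}=N^{\theta L/4}$. For the other factors, $Np^{d-4}\leq p^{-4}N^{\delta-1}$, and
\[
\binom{d+i-1}{d-4}=\binom{d+i-1}{i+3}\leq\binom{\lfloor4L\rfloor}{h+3}\leq(4e/\theta)^{\theta L+4}=O(N^{1/4}).
\]
So each of these $h$ factors is at most $N^{-1/2}$, and the expectation is at most $N^{-\theta L/4}$. There are at most $3L$ values of $d$. Hence (C) is typical, and the proof of Theorem \ref{T3} is complete. \qed

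\medskip
We end with the limits of the result.

\begin{example}
Condition (O) cannot simply be omitted. If $\mu$ is supported on $\{2,\infty\}$ and gives positive weight to both, then the arguments above show that (E) and (C) remain typical. The group is now right-angled, and inverting a single generator defines an automorphism which does not come from $\widehat G$.
\end{example}

\begin{remark}
We have not treated the measures with $\mu(\infty)=0$, nor those whose finite labels are all even. When $\mu(\infty)=0$, and $\mu$ gives positive weight to $2$ and to an odd number, the graph $\Delta_N$ is still typically prime and satisfies (O) and (C). So Theorem \ref{T4}(ii) applies, but Sections \ref{s:pairs} and \ref{s:chambers} do not. The hypothesis in Theorem \ref{T1} that $\Delta'$ is not complete was used only once, to exclude pairs of type (II) in Proposition \ref{partners}. We do not know whether it can be removed. By Theorem \ref{T2}(ii), any Artin group quasi-isometric to $G(\Delta)$ is in any case isomorphic to a finite index subgroup of $\widehat G$.
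\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AB} P Abramenko, K\,S Brown, \emph{Buildings: theory and applications}, Graduate Texts in Math. 248, Springer (2008).

\bibitem{BKMM} J Behrstock, B Kleiner, Y Minsky, L Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BKS} M Bestvina, B Kleiner, M Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. 12 (2008).

\bibitem{BMV} M\,A Blufstein, A Martin, N Vaskou, \emph{Homomorphisms between XL-type Artin groups}, preprint (2024).

\bibitem{BP} M\,A Blufstein, L Paris, \emph{Parabolic subgroups inside parabolic subgroups of Artin groups}, Proc. Amer. Math. Soc. 151 (2023); arXiv:2204.05142.

\bibitem{Bo} B Bollob\'as, \emph{Random graphs}, second edition, Cambridge Univ. Press (2001).

\bibitem{CC} R Charney, J Crisp, \emph{Automorphism groups of some affine and finite type Artin groups}, Math. Res. Lett. 12 (2005).

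\bibitem{CF} R Charney, M Farber, \emph{Random groups arising as graph products}, Algebr. Geom. Topol. 12 (2012).

\bibitem{CMW} R Charney, R Morris-Wright, \emph{Artin groups of infinite type: trivial centers and acylindrical hyperbolicity}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{CP} R Charney, L Paris, \emph{Convexity of parabolic subgroups in Artin groups}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem{Cr} J Crisp, \emph{Automorphisms and abstract commensurators of 2--dimensional Artin groups}, Geom. Topol. 9 (2005) 1381--1441.

\bibitem{DS} C Dru\c tu, M Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem{GP} E Godelle, L Paris, \emph{$K(\pi,1)$ and word problems for infinite type Artin--Tits groups, and applications to virtual braid groups}, Math. Z. 272 (2012).

\bibitem{GV} A Goldsborough, N Vaskou, \emph{Random Artin groups}, arXiv:2301.04211.

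\bibitem{Hu} J Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017).

\bibitem{HO} J Huang, D Osajda, \emph{Quasi-Euclidean tilings over 2-dimensional Artin groups and their applications}, arXiv:1711.00122.

\bibitem{HOV} J Huang, D Osajda, N Vaskou, \emph{Rigidity and classification results for large-type Artin groups}, arXiv:2407.19940.

\bibitem{KK} M Kapovich, B Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005).

\bibitem{Kr} D Krammer, \emph{The conjugacy problem for Coxeter groups}, Groups Geom. Dyn. 3 (2009).

\bibitem{vdL} H van der Lek, \emph{The homotopy type of complex hyperplane complements}, PhD thesis, Nijmegen (1983).

\bibitem{Mo} L Mosher, \emph{Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, arXiv:math/0308065.

\bibitem{MSW} L Mosher, M Sageev, K Whyte, \emph{Quasi-actions on trees II: finite depth Bass--Serre trees}, Mem. Amer. Math. Soc. 214 (2011).

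\bibitem{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint (September 2026), github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint (September 2026), github.com/openai/math.

\bibitem{Si} A Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).

\bibitem{Va} N Vaskou, \emph{Automorphisms of large-type free-of-infinity Artin groups}, preprint (2023).

\end{thebibliography}

\end{document}
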